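\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Walking on the Edge:\\ Banaszczyk and Koml\'os for Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Banaszczyk's theorem and the recently proved Koml\'os conjecture round a point of the cube to a nearby vertex. In many applications the rounded point must also be a spanning tree or, more generally, a basis of a matroid. It has been open whether such a constraint makes the optimal discrepancy larger.

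We show that it does not, up to a constant factor. We extend the Gram-Schmidt walk to every $0/1$ polytope, and prove that the best subgaussian parameter of an unbiased rounding is exactly half the length of the longest edge. Banaszczyk's theorem for all $0/1$ polytopes follows. We also prove the Koml\'os bound for all $0/1$ polytopes with sparse edges, and hence for all matroids. In particular, the $2\Delta-1$ violation for minimum cost degree-bounded matroid bases drops to $O(\sqrt{\Delta})$, which is optimal.
\end{abstract}

\section{Introduction}

Let $P\subseteq[0,1]^n$ be a $0/1$ polytope, that is, the convex hull of a nonempty subset of $\{0,1\}^n$. Given a point $x_0\in P$ and an $m\times n$ matrix $V$, we wish to find a vertex $y$ of $P$ for which the error $V(y-x_0)$ is small. When $P$ is the cube this is the vector balancing problem of discrepancy theory. For other polytopes it is a basic rounding task. There $P$ holds the constraints that must be met exactly, and the rows of $V$ are side constraints that may be violated a little.

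The case of the cube is now well understood. Write $\gamma_m$ for the standard Gaussian measure on $\R^m$. A random vector $Y$ is \emph{$\sigma$-subgaussian} if $\E\, e^{\ip{\theta}{Y}}\le e^{\sigma^2\|\theta\|_2^2/2}$ for every $\theta$.

\begin{theorem}[\cite{Ban98,BDGL18}]\label{thm:cube}
Suppose that the columns of $V$ have $\ell_2$ norm at most $1$. For every convex body $K$ with $\gamma_m(K)\ge1/2$ there is $\varepsilon\in\{-1,1\}^n$ with $V\varepsilon\in 5K$. Moreover, one can efficiently round any $x_0\in[0,1]^n$ to a random $y\in\{0,1\}^n$ such that $V(y-x_0)$ is $O(1)$-subgaussian.
\end{theorem}

The first statement is due to Banaszczyk. The second is due to Bansal, Dadush, Garg and Lovett, whose algorithm is the Gram-Schmidt walk. Under the same hypothesis, Koml\'os conjectured that some signing has $\|V\varepsilon\|_\infty=O(1)$. This was proved recently by Guo, Fang and Lu \cite{GFL26a}, who also gave an algorithm \cite{GFL26b}; an elementary proof is in \cite{KL26}. In particular, a set system in which each element lies in at most $\Delta$ sets has discrepancy $O(\sqrt\Delta)$, as Beck and Fiala \cite{BF81} had conjectured.

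\paragraph{Matroid constraints.}
Less is known when $P$ is the base polytope of a matroid, for instance a spanning tree polytope. Here the Beck-Fiala question becomes the degree-bounded matroid basis problem. Kir\'aly, Lau and Singh \cite{KLS12} used iterated rounding to find a basis that costs no more than the fractional solution and has error at most $2\Delta-1$ on every set. Bansal and Nagarajan \cite{BN16} obtained error $O(\sqrt\Delta\log n)$ by partial coloring. The semidefinite walks of \cite{BG17,Ban19} can be run inside a base polytope, but they lose a factor $\sqrt{\log n}$ already for the cube. Swap rounding \cite{CVZ10} gives Chernoff bounds, which grow with the sizes of the sets. See \cite{BLRT26} for recent work on matroid-constrained discrepancy.

The difficulty is that the exchanges between two bases cannot be made independently, so there is no fixed list of vectors to be signed. Strongly base-orderable matroids are an exception, and Ercan \cite{Erc26} transfers the new vector balancing results to this class by simultaneous exchanges. Graphic matroids need not belong to it. To our knowledge, the $O(\sqrt\Delta)$ bound has remained open even for spanning trees.

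\subsection{Main Results}

We show that what matters is the edges of $P$. Let
\[
\rho(P,V)=\max\{\|V(y-y')\|_2:\ y,y'\text{ are adjacent vertices of }P\},
\]
with $\rho=0$ if $P$ is a point. For the cube this is the largest column norm. Every edge of a matroid base polytope has direction $e_i-e_j$ \cite{GGMS87}, so there $\rho$ is at most twice the largest column norm.

\begin{theorem}[Gram-Schmidt walk on a polytope]\label{thm:walk}
For every $0/1$ polytope $P$, matrix $V$ and point $x_0\in P$, there is a random vertex $y$ of $P$ with $\E y=x_0$ such that $V(y-x_0)$ is $\rho(P,V)/2$-subgaussian. For rational input and $P$ given by a separation oracle, $y$ can be sampled in expected polynomial time.
\end{theorem}

The parameter is optimal for every $P$ and $V$. Indeed, if $x_0$ is the midpoint of a longest edge, then $\E y=x_0$ forces $y$ to be uniform on the two endpoints. For the cube the sharp constant is due to Harshaw, S\"avje, Spielman and Zhang \cite{HSSZ24}. Ercan \cite{Erc26} also studies Gaussian rounding on integral base polyhedra, so we make no claim of priority for subgaussian rounding of matroids as such. Theorem~\ref{thm:walk} needs no exchange property, and it yields the full form of Banaszczyk's theorem.

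\begin{theorem}[Banaszczyk for polytopes]\label{thm:bana}
There is an absolute constant $c$ with the following property. For all $P,V,x_0$ as above and every convex body $K\subseteq\R^m$ with $\gamma_m(K)\ge1/2$, some vertex $y$ of $P$ satisfies $V(y-x_0)\in c\,\rho(P,V)K$. If $K=-K$, the vertex of Theorem~\ref{thm:walk} does so with probability at least $1/2$.
\end{theorem}

Both results rest on the observation that every fractional coordinate is changed by an edge of the current face, and so can serve as a pivot. When the edges are sparse, the same observation shows that faces have large dimension. This lets us remove the last logarithmic factor in the $\ell_\infty$ norm.

\begin{theorem}[Koml\'os for matroids]\label{thm:komlos}
Let $P$ be a $0/1$ polytope in which adjacent vertices differ in at most $r\ge1$ coordinates, and let $A$ be a matrix with columns of $\ell_2$ norm at most $1$. Every $x_0\in P$ is a convex combination of vertices $y$ of $P$ satisfying
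\[
\|A(y-x_0)\|_\infty\le1750\,r^{3/2}.
\]
In particular, the bound $5000$ holds for the base polytope of every matroid.
\end{theorem}

Some dependence on $r$ is necessary, as the segment from $0$ to $(1,\dots,1)\in\R^r$ and a single all-ones row show. The proof of Theorem~\ref{thm:komlos} replaces the least squares step by a step that controls an eigenvalue. The idea of a spectral potential comes from the algorithm of \cite{GFL26b}; our contribution is to carry it out inside the faces of $P$. We prove Theorem~\ref{thm:komlos} as an existence statement and do not claim a polynomial running time for it.

\subsection{Other Results}

\paragraph{Degree-bounded matroid bases.}
Theorem~\ref{thm:komlos} determines the optimal violation in the problem of \cite{KLS12}. For graphic matroids, with the sets being cuts, this is the crossing spanning tree problem. We write $x(S)=\sum_{j\in S}x(j)$.

\begin{corollary}\label{cor:degree}
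Let $x_0$ be a point in the base polytope of a matroid on $[n]$, let $w\in\R^n$ be a cost vector, and let $S_1,\dots,S_m\subseteq[n]$ cover each element at most $\Delta$ times. There is a basis $B$ with $w(B)\le\ip{w}{x_0}$ and
\[
\big|\,|B\cap S_i|-x_0(S_i)\big|\le5000\sqrt\Delta\qquad\text{for all }i.
\]
The order $\sqrt\Delta$ is best possible.
\end{corollary}

\paragraph{Factorization norms.}
Theorem~\ref{thm:walk} also handles matrices with long columns, provided that they factor well.

\begin{corollary}\label{cor:gamma}
Let $A=RV$ have $m$ rows, where the rows of $R$ have $\ell_2$ norm at most $\beta$ and the columns of $V$ have $\ell_2$ norm at most $1$. Given $V$, a matroid independence oracle and a point $x_0$ of the base polytope, one can efficiently sample the indicator $y$ of a basis, with $\E y=x_0$, such that for every $\epsilon\in(0,1)$,
\[
\Pr\Big[\|A(y-x_0)\|_\infty>\beta\sqrt{2\ln(2m/\epsilon)}\Big]\le\epsilon.
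\]
\end{corollary}

\subsection{Organization of the Paper}
Section~\ref{sec:alg} describes the walk and Section~\ref{sec:analysis} proves Theorem~\ref{thm:walk}, with an overview in Section~\ref{sec:ideas}. Section~\ref{sec:komlos} proves Theorem~\ref{thm:komlos}. Theorem~\ref{thm:bana} and the corollaries are proved in Section~\ref{sec:apps}.

\section{Algorithm Description: The Walk on a Polytope}\label{sec:alg}

For $x\in P$ let $F(x)$ be the smallest face containing $x$, so that $x$ lies in its relative interior. Let $L(x)$ be the linear space parallel to $F(x)$. We call a coordinate \emph{alive} if it belongs to $N(x)=\{j:0<x(j)<1\}$. The alive coordinates are exactly those that are not constant on $F(x)$. In particular, $x$ is a vertex if and only if $N(x)=\emptyset$.

As in \cite{BDGL18}, the walk singles out one alive coordinate, the \emph{pivot}, and uses the others to cancel as much of its effect as possible. Here the cancellation must stay inside the current face.

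\begin{tcolorbox}
\textbf{Algorithm description:}\\
Input: a $0/1$ polytope $P$, a matrix $V$, and a point $x_0\in P$.\\
Output: a vertex of $P$.
\begin{enumerate}
\item For $t=1,2,\dots$, as long as $x_{t-1}$ is not a vertex:
\begin{enumerate}
\item Set $L_t=L(x_{t-1})$ and choose the pivot $p_t=\max N(x_{t-1})$.
\item Let $u_t$ minimize $\|Vu\|_2$ over all $u\in L_t$ with $u(p_t)=1$.
\item Let $[\delta_t^-,\delta_t^+]=\{\delta:x_{t-1}+\delta u_t\in P\}$. Choose $\delta_t\in\{\delta_t^-,\delta_t^+\}$ at random with mean zero, and set $x_t=x_{t-1}+\delta_tu_t$.
\end{enumerate}
\item Output the last point $x_T$.
\end{enumerate}
\end{tcolorbox}

\section{Algorithm Analysis}\label{sec:analysis}

\subsection{Preliminaries}

For $z\in[0,1]$ and $a\in\R$, let
\[
g(z,a)=ze^{(1-z)a}+(1-z)e^{-za}
\]
be the moment generating function of a centered Bernoulli variable with parameter $z$. Note that $g(z,0)=g(0,a)=g(1,a)=1$.

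\begin{lemma}\label{lem:g}
Let $z\in[0,1]$ and $a,\alpha\in\R$.
\begin{enumerate}
\item[(i)] If $\E\delta=0$ and $z+\delta\in[0,1]$ always, then $\E[e^{a\delta}g(z+\delta,a)]=g(z,a)$.
\item[(ii)] $g(z,a+\alpha)\le g(z,a)\exp\big((2|a||\alpha|+\alpha^2)/8\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The expression $e^{a\delta}g(z+\delta,a)=e^{-za}\big((z+\delta)e^a+1-z-\delta\big)$ is affine in $\delta$, which gives (i). The second derivative of $\ln g$ in $a$ is the variance of a $0/1$ variable, so it lies in $[0,1/4]$. The first derivative vanishes at $a=0$. Hence $|\partial_a\ln g|\le|a|/4$, and (ii) follows by integration.
\end{proof}

The next lemma contains everything that we use about edges.

\begin{lemma}\label{lem:edge}
Let $x\in P$ and $j\in N(x)$. There are adjacent vertices $y,y'$ of $P$ with $y-y'\in L(x)$ and $y(j)-y'(j)=1$. Moreover, if adjacent vertices differ in at most $r$ coordinates, then $\dim L(x)\ge|N(x)|/r$.
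\end{lemma}
\begin{proof}
The edges of $F(x)$ are edges of $P$, and their directions span $L(x)$. Choose a basis of $L(x)$ among these directions. Each $j\in N(x)$ is nonconstant on $F(x)$, so it lies in the support of a basis vector, where the entry is $\pm1$. The supports of the $\dim L(x)$ basis vectors thus cover $N(x)$.
\end{proof}

\subsection{Notation and Preliminary Observations}

Since $x_{t-1}$ is in the relative interior of its face, $\delta_t^-<0<\delta_t^+$. Each step ends in a proper subface, so $T\le n$. The points $x_t$ form a martingale, and therefore $\E x_T=x_0$.

Given a separation oracle, the affine hull of a minimal face and the endpoints of a chord can be computed in polynomial time \cite[Chapter~6]{GLS88}. Finding $u_t$ is a least squares problem. The encoding length of a basic solution is polynomially bounded, as it depends only on $V$ and the face. Each step multiplies the common denominator of $x_t$ by an integer of polynomial length. So the walk runs in expected polynomial time.

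From now on write $\rho=\rho(P,V)$, and put
\[
w_t=Vu_t,\qquad U_t=\{Vh:\ h\in L_t,\ h(p_t)=0\},\qquad U_0=\R^m.
\]
Step $t$ adds $\delta_tw_t$ to the error and $\delta_t$ to the pivot. A \emph{phase} is a maximal run of steps with the same pivot. It ends exactly when the pivot becomes integral.

\subsection{Main Ideas}\label{sec:ideas}

The analysis of \cite{BDGL18} treats $\|\theta\|_2^2$ as a budget, and charges each phase to its own subspace in an orthogonal decomposition of $\R^m$. A phase may have many steps, but they telescope because the pivot stays in a bounded interval.

For the cube, $w_t$ is a projection of the pivot's column. In a polytope that column need not be a feasible direction, and the edge that replaces it can change at every step. This turns out not to matter. The edge is needed only to certify that $\|w_t\|_2\le\rho$, while the orthogonality comes from the nesting of the faces. Steps at which a facet is hit before the pivot is integral are then paid for just as in the cube.

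\subsection{Phases and Dynamics of Pivots}

Let $d_t=w_t$ if step $t$ starts a phase, and $d_t=w_t-w_{t-1}$ otherwise.

\begin{lemma}\label{lem:orth}
We have $\|w_t\|_2\le\rho$ for all $t$, and the vectors $d_1,\dots,d_T$ are pairwise orthogonal.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:edge}, some edge direction is feasible in step 1(b), so $\|w_t\|_2\le\rho$. Optimality of $u_t$ also gives $w_t\perp U_t$. We claim that
\[
U_t\subseteq U_{t-1}\qquad\text{and}\qquad d_t\in U_{t-1}\cap U_t^\perp.
\]
This suffices, since for $s<t$ we then have $d_t\in U_s$ and $d_s\perp U_s$.

The claim is clear for $t=1$. If $t>1$ starts a phase, then the old pivot is integral at $x_{t-1}$, so every vector of $L_t\subseteq L_{t-1}$ vanishes at $p_{t-1}$. Thus $VL_t\subseteq U_{t-1}$, and the claim follows. Otherwise $p_t=p_{t-1}$, and $L_t\subseteq L_{t-1}$ gives $U_t\subseteq U_{t-1}$. The vector $u_t-u_{t-1}\in L_{t-1}$ vanishes at the pivot, so $d_t\in U_{t-1}$. Finally, both $w_t$ and $w_{t-1}$ are orthogonal to $U_t$.
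\end{proof}

Fix $\theta\in\R^m$. Let $\alpha_t=\ip{\theta}{d_t}$, and define
\[
Q_t=\sum_{\text{phases }I}\Big(\sum_{s\in I,\ s\le t}|\alpha_s|\Big)^2.
\]

\begin{lemma}\label{lem:budget}
$Q_T\le\rho^2\|\theta\|_2^2$ with probability one.
\end{lemma}
\begin{proof}
Let $\hat d_s=d_s/\|d_s\|_2$, or $0$ if $d_s=0$. If a phase $I$ ends at step $t$, then $\sum_{s\in I}d_s=w_t$, so $\sum_{s\in I}\|d_s\|_2^2\le\rho^2$ by Lemma~\ref{lem:orth}. By Cauchy-Schwarz,
\[
\Big(\sum_{s\in I}|\alpha_s|\Big)^2\le\rho^2\sum_{s\in I}\ip{\theta}{\hat d_s}^2.
\]
Sum over the phases and apply Bessel's inequality.
\end{proof}

\subsection{Bounding Discrepancy}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Let $Y_t=\ip{\theta}{V(x_t-x_0)}$ and $a_t=\ip{\theta}{w_t}$. Set $Z_0=1$ and
\[
Z_t=\exp(Y_t-Q_t/8)\;g\big(x_t(p_t),a_t\big)\qquad(1\le t\le T).
\]
We show that $Z_t$ is a supermartingale. Condition on the first $t-1$ steps. They determine $a_t$, $\alpha_t$, $Q_t$ and $z=x_{t-1}(p_t)$. Since $Y_t=Y_{t-1}+a_t\delta_t$ and $x_t(p_t)=z+\delta_t$, Lemma~\ref{lem:g}(i) gives
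\[
\E_{t-1}Z_t=\exp(Y_{t-1}-Q_t/8)\,g(z,a_t).
\]

Let $a=a_t-\alpha_t$ be the sum of the earlier $\alpha_s$ in the current phase. By the triangle inequality, $Q_t-Q_{t-1}\ge2|a||\alpha_t|+\alpha_t^2$. So Lemma~\ref{lem:g}(ii) yields
\[
\E_{t-1}Z_t\le\exp(Y_{t-1}-Q_{t-1}/8)\,g(z,a).
\]
The right side equals $Z_{t-1}$. Inside a phase this holds because $a=a_{t-1}$. At the start of a phase it holds because $a=0$ and the previous pivot, if any, is integral, so both factors $g$ equal $1$.

As $T\le n$, we get $\E Z_T\le1$. The last pivot is integral, so $Z_T=\exp(Y_T-Q_T/8)$. Lemma~\ref{lem:budget} now gives $\E e^{Y_T}\le e^{\rho^2\|\theta\|_2^2/8}$.
\end{proof}

\section{The Koml\'os Bound}\label{sec:komlos}

We now prove Theorem~\ref{thm:komlos}. We define a closed set of \emph{admissible} points of $P$ that contains $x_0$ and whose integral points have small error. We then show that from any admissible point other than a vertex one can move both ways along a line and stay admissible.

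Three ingredients come from earlier work on the cube. Rows of large norm are kept exact, as in \cite{BF81}. Each other row carries a reserve that is released as coordinates move, as in \cite{BDG16,LRR17}. A spectral potential, in the spirit of \cite{GFL26b}, keeps the rows with little slack from concentrating on few coordinates. We arrange that these impose fewer than $|N(x)|/r$ linear conditions, so that Lemma~\ref{lem:edge} leaves a direction within the face.

\subsection{Admissible Points}

Set
\[
\kappa=5r,\quad\eta=\frac1{20r},\quad\tau=420r,\quad\Lambda=\frac{16}{5r\tau^4},\quad\omega=\frac{\Lambda}{12\kappa},\quad C=2\omega^{-1/4}.
\]
Then $C=840\,(75/4)^{1/4}r^{3/2}$, which lies between $1700r^{3/2}$ and $1750r^{3/2}$. Let $a_1,\dots,a_{2m}$ be the rows of $A$ and of $-A$, so that $\sum_ia_{ij}^2\le2$ for each $j$. For $J\subseteq[n]$ write $M_i(J)=\sum_{j\in J}a_{ij}^2$.

Call $S\subseteq[n]$ \emph{flat} for row $i$ if $0<a_{ij}^2\le\eta M_i(S)$ for all $j\in S$. The empty set is flat, and so is any union of flat sets. Hence each $J$ has a largest flat subset $S_i(J)$, and it grows with $J$.

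\begin{lemma}\label{lem:peel}
For every row $i$ and set $J$, with $S=S_i(J)$,
\[
\sum_{j\in J\setminus S}|a_{ij}|+2\sqrt{M_i(S)/\eta}\le2\sqrt{M_i(J)/\eta}.
\]
\end{lemma}
\begin{proof}
Delete the zero entries from $J$. While the current set is not flat and has mass $M$, delete some $j$ with $a_{ij}^2>\eta M$. Such a $j$ is not in $S$, so the process ends at $S$. Each deletion lowers $2\sqrt{M/\eta}$ by at least $a_{ij}^2/\sqrt{\eta M}\ge|a_{ij}|$.
\end{proof}

For $x\in P$ and a set $N\supseteq N(x)$, write $S_i=S_i(N)$ and define
\begin{align*}
q_i&=\sum_{j\in S_i}a_{ij}^2\,x(j)(1-x(j))\le M_i(S_i)/4,\\
D_i(x,N)&=\ip{a_i}{x-x_0}+\sum_{j\in N\setminus S_i}\big(\max(a_{ij},0)-a_{ij}x(j)\big)+\sqrt{q_i}+2\sqrt{M_i(S_i)/\eta}.
\end{align*}
Thus $D_i$ is the error of row $i$, with each entry of $N\setminus S_i$ rounded in the worst way, plus a reserve. Each term of the middle sum lies in $[0,|a_{ij}|]$.

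\begin{lemma}\label{lem:D}
Let $N\supseteq N'\supseteq N(x)$.
\begin{enumerate}
\item[(i)] $D_i(x,N')\le D_i(x,N)$.
\item[(ii)] If $M_i(N)\le\kappa$ and $\ip{a_i}{x-x_0}=0$, then $D_i(x,N)\le C/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $J=S_i(N)\cap N'$, so that $S_i(N')=S_i(J)$. Passing from $N$ to $N'$ does not increase $q_i$. The only new terms in the middle sum are those with $j\in J\setminus S_i(J)$. By Lemma~\ref{lem:peel} they are paid for by the decrease of the last term.

For (ii), Lemma~\ref{lem:peel} gives $D_i\le2\sqrt{\kappa/\eta}+\sqrt\kappa/2\le22r$.
\end{proof}

Now take $N=N(x)$, and let $s_i=C-D_i(x,N)$ be the \emph{slack} of row $i$. Call the row \emph{large} if $M_i(N)>\kappa$, and \emph{small} otherwise. A small row is \emph{active} if $S_i\neq\emptyset$. Let $b_i\in\R^N$ have entries $a_{ij}^2$ on $S_i$ and $0$ elsewhere. Consider the $N\times N$ matrix
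\[
B(x)=\sum_{i\text{ active}}s_i^{-4}\,b_ib_i^T\;+\;\omega\kappa\sum_{i\text{ large}}\diag(a_{ij}^2)_{j\in N}\;+\;\frac\omega n\mathbf1\mathbf1^T,
\]
and let $B_1(x)$ denote the first sum. The point $x$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\ip{a_i}{x-x_0}=0$ for every large row;
\item[(A2)] $s_i\ge0$ for every small row, and $s_i>0$ for every active row;
\item[(A3)] $\lambda_{\max}(B(x))\le\Lambda$, if $N\neq\emptyset$.
\end{enumerate}

The diagonal term holds a place for rows that will become small later. Indeed, by Cauchy-Schwarz, an active row with $s_i\ge C/2$ satisfies
\begin{equation}\label{eq:place}
s_i^{-4}\,b_ib_i^T\preceq\omega\kappa\,\diag(a_{ij}^2)_{j\in N}.
\end{equation}
Also, at every point,
\begin{equation}\label{eq:rest}
\|B-B_1\|\le2\omega\kappa+\omega\le\Lambda/4.
\end{equation}

\begin{lemma}\label{lem:closed}
The admissible points form a closed set containing $x_0$.
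\end{lemma}
\begin{proof}
At $x_0$ every small row has $s_i\ge C/2$ by Lemma~\ref{lem:D}(ii). Hence \eqref{eq:place} gives $\|B(x_0)\|\le2\omega\kappa+\omega\le\Lambda$, and $x_0$ is admissible.

Let admissible points $x^{(k)}$ converge to $x$. We may assume that they share one alive set $N$, which contains $N'=N(x)$. A row that is large at $x$ is large along the sequence, so (A1) holds at $x$.

Call a row \emph{new} if it is large along the sequence and small at $x$. Its error at $x$ is zero, so its slack there is at least $C/2$. For a row that is small along the sequence, Lemma~\ref{lem:D}(i) and continuity of $D_i(\cdot,N)$ give $s_i(x)\ge\lim_ks_i(x^{(k)})$. If this row is active at $x$, then it is active along the sequence. For every row that is active along the sequence the limit is positive, since (A3) implies $s_i^{-4}\|b_i\|_2^2\le\Lambda$. This proves (A2).

For (A3), let $B'$ be the principal submatrix of $\lim_kB(x^{(k)})$ on $N'$, so that $\lambda_{\max}(B')\le\Lambda$. For each new row, replace its diagonal term in $B'$ by its term in $B_1(x)$, or by zero if it is not active. By \eqref{eq:place} the resulting matrix $B''$ satisfies $B''\preceq B'$. For the rows that were already active, passing to $x$ can only increase $s_i$ and shrink $S_i$. Hence $0\le B(x)\le B''$ entrywise. The top eigenvalue is monotone on nonnegative matrices, so $\lambda_{\max}(B(x))\le\Lambda$.
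\end{proof}

\subsection{Finding a Direction}

\begin{lemma}\label{lem:move}
If $x$ is admissible and not a vertex, then there is $h\neq0$ such that $x+th$ is admissible for all sufficiently small $|t|$.
\end{lemma}
\begin{proof}
Let $N=N(x)$. We choose $h\in L(x)\subseteq\R^N$. For small $|t|$ the point $x+th$ lies in $P$ and has the same alive set. The slack of a small inactive row does not depend on $t$. The slack of an active row is smooth in $t$, since $q_i>0$.

To preserve (A1) we require $\ip{a_i}{h}=0$ for every large row. Opposite rows give the same equation and the columns of $A$ have norm at most $1$. So these are \emph{fewer than} $|N|/\kappa=|N|/(5r)$ equations. If $\lambda_{\max}(B(x))<\Lambda$, Lemma~\ref{lem:edge} provides a nonzero solution and we are done by continuity.

Assume then that $\lambda_{\max}(B(x))=\Lambda$. All entries of $B$ are positive, so this eigenvalue is simple and has a positive unit eigenvector $u$. Moreover,
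\begin{equation}\label{eq:mass}
\sum_{i\text{ active}}s_i^{-4}M_i(S_i)^2\le\mathbf1^TB\mathbf1\le\Lambda|N|.
\end{equation}
A dot denotes a derivative in $t$ at $t=0$, and $\bar a_i$ is $a_i$ with the entries outside $S_i$ set to zero. For an active row,
\begin{equation}\label{eq:derivs}
\dot D_i=\ip{\bar a_i}{h}+\frac{\dot q_i}{2\sqrt{q_i}},\qquad
\ddot D_i=-\frac1{\sqrt{q_i}}\sum_j\bar a_{ij}^2h(j)^2-\frac{\dot q_i^{\,2}}{4q_i^{3/2}}.
\end{equation}
Note that $\dot D_i$ and $\dot B$ are linear in $h$. We impose three more families of equations, each of size at most $|N|/(5r)$.

\smallskip\noindent\emph{Dangerous rows.}
An active row is dangerous if $s_i<\tau\sqrt{q_i}$. For these we require $\dot D_i=0$. Each contributes more than $16/\tau^4$ to \eqref{eq:mass}, so there are at most $\Lambda\tau^4|N|/16=|N|/(5r)$ of them.

\smallskip\noindent\emph{The top of the spectrum.}
We require $\dot Bu$ to be orthogonal to all eigenvectors of $B$ with eigenvalue at least $\Lambda/2$. By flatness $\|b_i\|_2^2\le\eta M_i(S_i)^2$, so \eqref{eq:mass} gives $\tr B_1\le\eta\Lambda|N|$. By \eqref{eq:rest}, the number of these eigenvalues is at most the number of eigenvalues of $B_1$ that are at least $\Lambda/4$. This is at most $4\eta|N|=|N|/(5r)$.

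\smallskip\noindent\emph{Correlations.}
For active rows put $c_i=4s_i^{-5}\ip{b_i}{u}^2/\sqrt{q_i}>0$. Let $G=\sum_ic_i\bar a_i\bar a_i^T$, and let $H$ be its diagonal part. On the coordinates where $H$ is positive, $H^{-1/2}GH^{-1/2}$ has trace at most $|N|$. So it has at most $|N|/(5r)$ eigenvalues above $5r$. We require $H^{1/2}h$ to be orthogonal to the corresponding eigenvectors, which ensures
\begin{equation}\label{eq:iso}
h^TGh\le5r\,h^THh.
\end{equation}

In total there are fewer than $|N|/r$ equations, so by Lemma~\ref{lem:edge} they have a nonzero solution $h\in L(x)$. If $h^THh=0$, then $h$ vanishes on $S_i$ for every active row. In that case all slacks and the matrix $B$ are constant in $t$, and we are done. So assume $h^THh>0$.

Let $\lambda(t)=\lambda_{\max}(B(x+th))$. It is smooth near $0$, and $\dot\lambda=u^T\dot Bu=0$. Let $(\lambda_l,u_l)$ range over the other eigenpairs of $B$. The second order perturbation formula and our condition on $\dot Bu$ give
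\[
\ddot\lambda=u^T\ddot Bu+2\sum_l\frac{(u_l^T\dot Bu)^2}{\Lambda-\lambda_l}\le u^T\ddot Bu+\frac4\Lambda\|\dot Bu\|_2^2.
\]
Here
\[
u^T\ddot Bu=\sum_i\big(20s_i^{-6}\dot D_i^2+4s_i^{-5}\ddot D_i\big)\ip{b_i}{u}^2,\qquad
\dot Bu=\sum_i\big(4s_i^{-3}\dot D_i\ip{b_i}{u}\big)\,s_i^{-2}b_i.
\]
The vectors $s_i^{-2}b_i$ have $\sum_i(s_i^{-2}b_i)(s_i^{-2}b_i)^T=B_1\preceq\Lambda I$. Therefore $\|\dot Bu\|_2^2\le16\Lambda\sum_is_i^{-6}\dot D_i^2\ip{b_i}{u}^2$, and
\begin{equation}\label{eq:second}
\ddot\lambda\le\sum_{i\text{ active}}c_i\sqrt{q_i}\,\Big(\frac{21\dot D_i^2}{s_i}+\ddot D_i\Big).
\end{equation}

For a row that is not dangerous, \eqref{eq:derivs} gives
\[
\frac{21\dot D_i^2}{s_i}\le\frac{21}{\tau\sqrt{q_i}}\Big(2\ip{\bar a_i}{h}^2+\frac{\dot q_i^{\,2}}{2q_i}\Big)\le\frac{\ip{\bar a_i}{h}^2}{10r\sqrt{q_i}}+\frac{\dot q_i^{\,2}}{4q_i^{3/2}}.
\]
For a dangerous row the left side is zero, so the final bound holds as well. Substituting this and \eqref{eq:derivs} into \eqref{eq:second}, and then using \eqref{eq:iso}, we obtain
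\[
\ddot\lambda\le\frac1{10r}\,h^TGh-h^THh\le-\frac12\,h^THh<0.
\]
Hence $\lambda(t)\le\Lambda$ for all small $|t|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:komlos}]
By Lemma~\ref{lem:closed} the set $X$ of admissible points is compact and contains $x_0$. So $x_0$ is a convex combination of extreme points of the convex hull of $X$. These belong to $X$, and by Lemma~\ref{lem:move} they are vertices of $P$. At a vertex $y$ all rows are small and $D_i=\ip{a_i}{y-x_0}$. Thus (A2) says that $\|A(y-x_0)\|_\infty\le C$. For matroids take $r=2$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Banaszczyk's Theorem for Polytopes}

We use Talagrand's comparison theorem \cite{Tal21} in the following form. There is an absolute constant $C_0$ such that, if $Y$ is $\sigma$-subgaussian in $\R^d$, $G$ is standard Gaussian, and $W\subseteq\R^d$ is bounded, then
\[
\E\sup_{w\in W}\ip{w}{Y}\le C_0\,\sigma\,\E\sup_{w\in W}\ip{w}{G}.
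\]
The reduction to centered bodies follows the recentering argument of Dadush, Garg, Lovett and Nikolov \cite{DGLN16}, with faces of $P$ in place of faces of the cube. We include the two standard facts that it needs. For a subspace $R$, let $\gamma_R$ be the standard Gaussian measure on $R$, which is a point mass if $R=\{0\}$.

\begin{lemma}\label{lem:gauss}
Let $K\subseteq\R^d$ be a compact convex set with $\gamma_d(K)\ge1/2$.
\begin{enumerate}
\item[(i)] $\gamma_R(K\cap R)\ge1/2$ for every linear subspace $R$.
\item[(ii)] If $\int_Kz\,d\gamma_d(z)=0$ and $Y$ is $\sigma$-subgaussian with $\sigma\le1/(22C_0)$, then $\Pr[Y\in K]\ge1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) it suffices to treat $R=e^\perp$ for a unit vector $e$. The origin is interior to $K$, since a bounded subset of a halfspace through the origin has measure below $1/2$. This settles $d=1$. For $d>1$, let $\Phi$ be the normal distribution function. By Ehrhard's inequality \cite{Ehr83}, $f(t)=\Phi^{-1}\big(\gamma_R((K-te)\cap R)\big)$ is concave. So $f(t)\le f(0)+at$ for some $a$. With $\xi$ standard normal,
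\[
1/2\le\gamma_d(K)\le\E\,\Phi(f(0)+a\xi)=\Phi\big(f(0)/\sqrt{1+a^2}\big),
\]
and hence $f(0)\ge0$.

For (ii), we first show that $K$ contains the ball of radius $1/10$. If not, $\ip{z}{e}\le1/10$ on $K$ for some unit vector $e$. The part of $K$ with $\ip{z}{e}\le-1/2$ then has measure at least $1/2-0.6/\sqrt{2\pi}>1/4$. This gives $\int_K\ip{z}{e}\,d\gamma_d\le1/10-1/8<0$, a contradiction.

The gauge $\|\cdot\|_K$ is therefore $10$-Lipschitz. By the Gaussian Poincar\'e inequality, $\|G\|_K$ has standard deviation at most $10$. It has a median of at most $1$, so $\E\|G\|_K\le11$. Talagrand's theorem, applied to the polar of $K$, gives $\E\|Y\|_K\le1/2$. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bana}]
Take $c=11C_0$. If $\rho=0$ then $V$ is constant on $P$ and there is nothing to prove. Otherwise rescale $V$ so that $c\rho=1$. For a face $F$, let $R_F$ be the image under $V$ of the linear space parallel to $F$. For $x\in F$ put
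\[
K(x,F)=\big(K-V(x-x_0)\big)\cap R_F,\qquad\mu(x,F)=\gamma_{R_F}(K(x,F)).
\]
Lemma~\ref{lem:gauss}(i) gives $\mu(x_0,F(x_0))\ge1/2$. Let $F$ be an inclusion-minimal face having a point with $\mu(\cdot,F)\ge1/2$, and let $x$ maximize $\mu(\cdot,F)$ over $F$. If $x$ lay in a proper face $F'$ of $F$, then $K(x,F')=K(x,F)\cap R_{F'}$ would have measure at least $1/2$, contradicting minimality. So $F=F(x)$.

If $R_F=\{0\}$, every vertex of $F$ works. Otherwise, moving $x$ within $F$ translates $K(x,F)$ by an arbitrary small vector of $R_F$. As $x$ is a maximizer, the derivative of the measure under translation vanishes. That is, $\int_{K(x,F)}z\,d\gamma_{R_F}(z)=0$.

Run the walk from $x$. It ends at a vertex $y$ of $F$, and $V(y-x)\in R_F$ is $1/(22C_0)$-subgaussian. By Lemma~\ref{lem:gauss}(ii), with probability at least $1/2$ we have $V(y-x)\in K(x,F)$, and hence $V(y-x_0)\in K$. If $K=-K$, then Lemma~\ref{lem:gauss}(ii) applies directly to $K$ and the walk started at $x_0$.
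\end{proof}

\subsection{Degree-Bounded Matroid Bases}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Apply Theorem~\ref{thm:komlos} to the incidence matrix of the sets divided by $\sqrt\Delta$. This writes $x_0$ as a convex combination of bases that all obey the stated bound. One of them costs at most $\ip{w}{x_0}$.

For the lower bound, let $\Delta$ be a power of two and let $H$ be a Hadamard matrix of order $\Delta$. Take the partition matroid on $[\Delta]\times\{-1,1\}$ whose bases pick one element $(j,\varepsilon_j)$ for each $j$. Let $x_0\equiv1/2$ and $S_i=\{(j,H_{ij}):j\in[\Delta]\}$. The error on $S_i$ is $(H\varepsilon)_i/2$. Since $\|H\varepsilon\|_2=\Delta$, some error has absolute value at least $\sqrt\Delta/2$.
\end{proof}

\subsection{Factorization Norms}

\begin{proof}[Proof of Corollary~\ref{cor:gamma}]
An independence oracle yields a separation oracle for the base polytope \cite{GLS88}. Run the walk with the matrix $V$. Since $\rho\le2$, the vector $V(y-x_0)$ is $1$-subgaussian. Each coordinate of $A(y-x_0)$ therefore exceeds $t$ in absolute value with probability at most $2e^{-t^2/(2\beta^2)}$. A union bound over the rows finishes the proof.
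\end{proof}

\section{Conclusion and Open Questions}

The bounds of Banaszczyk and Koml\'os survive an arbitrary matroid constraint, and for Banaszczyk's bound the polytope enters only through its longest edge. We do not know whether the same is true in the $\ell_\infty$ norm. Does every point $x_0$ of every $0/1$ polytope have a vertex $y$ with $\|V(y-x_0)\|_\infty=O(\rho(P,V))$? Theorem~\ref{thm:walk} gives this up to a factor $O(\sqrt{\log m})$.

Our two roundings are also different processes. It would be interesting to find, for every matroid, one efficiently samplable distribution on bases whose error is both $O(1)$-subgaussian and bounded in every coordinate.

\end{document}
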